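\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{definition}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{remark}[thm]{Remark}
\newtheorem{ques}[thm]{Question}
\numberwithin{equation}{section}

\newcommand{\g}{\mathfrak g}
\newcommand{\hg}{\widehat{\mathfrak g}}
\newcommand{\m}{\mathfrak m}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Prim}{\operatorname{P}}
\newcommand{\HL}{\operatorname{H}}

\begin{document}

\title[The finitely presented Kurosh problem]{The Kurosh problem for finitely presented restricted Lie algebras and connected cocommutative Hopf algebras}
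\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a finitely presented algebraic restricted Lie algebra is finite-dimensional, over any field of positive characteristic.
More precisely, if $L$ is defined by relations $r_1,\dots,r_m$, then every algebraic element of its restricted enveloping algebra has degree at most the product of the degrees of the $r_i$.
We deduce that Higman's embedding theorem fails for restricted Lie algebras.
Moreover, we show that a connected cocommutative Hopf algebra is finite-dimensional whenever it is finitely presented and algebraic.
\end{abstract}

\maketitle

\tableofcontents
\setcounter{section}{-1}

\section{Introduction}
The Burnside problem for groups and the Kurosh problem for algebras ask whether a finitely generated object is finite when each of its elements generates a finite one. Restricted Lie algebras connect the two problems, since they arise both from filtrations of groups and as primitive elements of Hopf algebras. Jacobson asked under which hypotheses the answer is positive for them \cite[Chapter V, Exercise 17]{Ja}. Some hypothesis is needed. Golod's construction \cite{Go} yields infinite-dimensional finitely generated nil restricted Lie algebras, and further examples appear in \cite{BO,Pe,SZ}. On the other hand, no such example satisfies a polynomial identity \cite{Ze}.

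A natural hypothesis to try is finite presentation. For groups and associative algebras it does not suffice: the recent preprint \cite{OAI} constructs an infinite finitely presented periodic group and an infinite-dimensional finitely presented nil algebra over $\mathbb F_2$. An older sign that finite presentation is a weak constraint is Higman's theorem \cite{Hi}, by which every finitely generated recursively presented group embeds in a finitely presented one. Belyaev \cite{Bel} proved its analogue for associative algebras; for ordinary Lie algebras see \cite{Bok,Ku,Ch}. To our knowledge, neither the finitely presented Kurosh problem nor the embedding problem has been settled for restricted Lie algebras. We settle both, and in each case the answer is the opposite of the one for groups.

Throughout, $k$ is an arbitrary field of characteristic $p>0$. A restricted Lie algebra $L$ is regarded as a subspace of its restricted enveloping algebra $u(L)$, so that its $p$-map is $x\mapsto x^p$. An element $a$ of an associative algebra is \emph{algebraic} if $k[a]$ is finite-dimensional, and $\dim k[a]$ is then its \emph{degree over $k$}. By the PBW theorem, $x\in L$ is algebraic if and only if $x,x^p,x^{p^2},\dots$ are linearly dependent. An associative or restricted Lie algebra is \emph{algebraic} if all its elements are. In particular, nil algebras are algebraic. For Hopf algebras we follow \cite{Mo}. We write $H^+$ for the augmentation ideal and $\Prim(H)$ for the primitive space, and we call $H$ \emph{connected} if its coradical is $k1$.

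\begin{definition}\label{D:pres}
Let $F(X)\subseteq k\langle X\rangle$ be the free restricted Lie algebra on a set $X$. For nonzero $r_1,\dots,r_m\in F(X)$, denote by $\langle X\mid r_1,\dots,r_m\rangle$ the quotient of $F(X)$ by the restricted ideal they generate. It is \emph{finitely presented} if $X$ is finite. We attach to the presentation the integer
\[
b=\sum_{i=1}^m\lfloor \log_p\deg r_i\rfloor ,
\]
where $\deg r_i$ is the degree of $r_i$ as a noncommutative polynomial. Thus $p^b\le\prod_i\deg r_i$.
\end{definition}

Our first theorem is a bound of B\'ezout type. It does not require $X$ to be finite.

\begin{thm}\label{thmA}
The following hold for $L=\langle X\mid r_1,\dots,r_m\rangle$:
\begin{itemize}
\item[(a)] Every subspace of $L$ consisting of algebraic elements has dimension at most $b$.
\item[(b)] Every algebraic element of $u(L)$ has degree at most $p^b$ over $k$.
\item[(c)] Every finitely generated algebraic subalgebra of $u(L)$ is finite-dimensional, and every nil subalgebra $N$ of $u(L)$ satisfies $N^{p^b}=0$.
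\end{itemize}
\end{thm}

All three bounds are attained by $\langle x\mid x^{p^b}\rangle$. Applying (a) to $L$ itself answers the finitely presented Kurosh problem.

\begin{cor}\label{corA}
A finitely presented algebraic restricted Lie algebra is finite-dimensional. Its dimension is at most $b$, for any finite presentation.
\end{cor}

Theorem \ref{thmA} also shows that the examples of \cite{BO,Pe,SZ} are not subalgebras of finitely presented restricted Lie algebras. The same is true of a much simpler algebra.

\begin{example}\label{E:W}
Let $W$ be the restricted Lie subalgebra of $M_2(k[t])$ generated by
\[
x=\begin{pmatrix} t&0\\0&0\end{pmatrix},\qquad y=\begin{pmatrix}0&1\\0&0\end{pmatrix}.
\]
It is defined over $\mathbb F_p$, and matrix multiplication decides whether a given element of the free restricted Lie algebra on $x,y$ over $\mathbb F_p$ is a relation. So $W$ is recursively presented and has solvable word problem.
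\end{example}

Write $\HL^2(L)=\Ext^2_{u(L)}(k,k)$. Our second result shows that even the homological weakening of finite presentation is an obstruction to embedding.

\begin{thm}\label{thmB}
Let $L$ be a restricted Lie algebra which either has finitely many defining relations, or is finitely generated with $\dim\HL^2(L)<\infty$. Then $W$ is not isomorphic to a restricted subalgebra of $L$. In fact, $u(W)$ is not isomorphic to a subalgebra of $u(L)$.
\end{thm}

Hence the restricted analogue of Higman's theorem is false. So are the analogues of the Boone--Higman conjecture \cite{BH} and of Leary's theorem \cite{Le} that every countable group embeds in a group of type $\mathrm{FP}_2$. The obstruction comes from the $p$-map alone. Indeed, the ordinary Lie algebra generated by $x$ and $y$ is metabelian, and so embeds in a finitely presented Lie algebra by a theorem of Baumslag \cite{Bau}.

Finally, restricted enveloping algebras are the connected cocommutative Hopf algebras of height at most one. We extend the Kurosh theorem to all heights.

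\begin{thm}\label{thmC}
Let $H$ be a cocommutative Hopf algebra over $k$.
\begin{itemize}
\item[(a)] If $H$ is connected, and is finitely presented and algebraic as an algebra, then $H$ is finite-dimensional.
\item[(b)] More generally, if $H$ is connected and is a quotient algebra of some finitely presented algebraic algebra, then $H$ is finite-dimensional.
\item[(c)] If $H$ is pointed, finitely presented and algebraic, then it is finite-dimensional if and only if it has finitely many group-like elements.
\end{itemize}
\end{thm}

The proofs rest on the following observation. A restricted Lie algebra with $m$ relations is obtained from the universal $p$-envelope of an ordinary Lie algebra by killing $m$ \emph{central} elements. The consequences of a central relation are just the linear combinations of its $p$-power iterates, so each relation can make at most one direction algebraic. The homological form of this goes back to Hochschild \cite{Ho}, whose six-term exact sequence produces classes in $\HL^2(L)$ from $p$-semilinear maps $L\to k$. Our treatment of annihilators is in the spirit of the valuation method by which Cohn \cite{Co} embedded enveloping algebras in skew fields.

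Section \ref{S:Pre} recalls the universal $p$-envelope. In Section \ref{S:Cover} we construct the central cover and choose good generators for its kernel. Theorem \ref{thmA} is proved in Section \ref{S:A}, and Theorem \ref{thmB} in Section \ref{S:B}. Section \ref{S:C} treats Hopf algebras and proves Theorem \ref{thmC}. That proof uses the Verschiebung, so it leaves the following question open.

\begin{ques}
Does Theorem \ref{thmC} (a) hold without cocommutativity?
\end{ques}

\section{Preliminary results}\label{S:Pre}
Let $\g$ be a Lie algebra of any dimension, with ordered basis $\{e_i\}$. No $p$-map on $\g$ is assumed. The \emph{universal $p$-envelope} $\hg$ is the span in $U(\g)$ of the elements $e_i^{p^j}$ with $j\ge0$. The next facts are standard; see \cite[Chapter 2]{SF}.

\begin{lem}\label{L:hat}
The following hold:
\begin{itemize}
\item[(a)] $[\hg,\hg]\subseteq\g$, and $\hg$ is the restricted Lie subalgebra of $U(\g)$ generated by $\g$.
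\item[(b)] $u(\hg)=U(\g)$.
\item[(c)] Every Lie algebra map from $\g$ to a restricted Lie algebra $L$ extends uniquely to a restricted map $\hg\to L$.
\end{itemize}
\end{lem}
\begin{proof}
(a) Since $\ad(e_i^{p^j})=(\ad e_i)^{p^j}$, we have $[\hg,\g]\subseteq\g$. For $a\in\hg$ it follows that $[e_i^{p^j},a]=(\ad e_i)^{p^j-1}[e_i,a]\in\g$. Jacobson's formula for the $p$-th power of a sum now shows that $\hg$ is closed under $p$-th powers.

(b) Expanding exponents in base $p$ identifies the restricted monomials in the $e_i^{p^j}$ with the PBW monomials in the $e_i$.

(c) The induced algebra map $U(\g)\to u(L)$ sends $\hg$ into $L$. Uniqueness follows from (a).
\end{proof}

We use the PBW filtration of $U(\g)$. A nonzero $a\in U(\g)$ has a symbol $\sigma(a)$ in the symmetric algebra $S(\g)$, and $\sigma(aa')=\sigma(a)\sigma(a')$. Let $\g^{(j)}\subseteq S(\g)$ be the span of the $e_i^{p^j}$, for fixed $j$. Every nonzero $a\in\hg$ has PBW degree $p^j$ for some $j$, and then $\sigma(a)\in\g^{(j)}$. We call $j$ the \emph{level} of $a$ and denote it by $\ell(a)$. Clearly
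\[
\ell(a^p)=\ell(a)+1,\qquad \sigma(a^p)=\sigma(a)^p .
\]
For a subspace $E\subseteq\hg$, let $E_j$ consist of $0$ and the elements of $E$ of level at most $j$, and put $E_{-1}=0$. Taking symbols identifies $\gr_jE=E_j/E_{j-1}$ with a subspace of $\g^{(j)}$.

\begin{lem}\label{L:Frob}
Elements $v_1,\dots,v_s\in\g^{(j)}$ are linearly independent if and only if $v_1^p,\dots,v_s^p\in\g^{(j+1)}$ are.
\end{lem}
\begin{proof}
Passing from the first family to the second raises every entry of the coordinate matrix to the $p$-th power, and hence does the same to every minor.
\end{proof}

\begin{definition}\label{D:red}
A finite family $z_1,\dots,z_c$ of nonzero elements of $\hg$ is \emph{reduced} if the elements
\[
\sigma(z_i)^{p^{\,j-\ell(z_i)}}\in\g^{(j)},\qquad 1\le i\le c,
\]
are linearly independent for some $j\ge\max_i\ell(z_i)$. Its \emph{weight} is $\sum_i\ell(z_i)$.
\end{definition}

By Lemma \ref{L:Frob}, the condition does not depend on $j$. A subfamily of a reduced family is reduced.

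\section{A central cover}\label{S:Cover}
We first put finitely generated central subalgebras of $\hg$ into a normal form. The procedure is the Euclidean algorithm for $p$-polynomials.

\begin{lem}\label{L:reduce}
Let $C$ be a central restricted subalgebra of $\hg$, generated by nonzero elements $y_1,\dots,y_m$. Then $C$ is generated by a reduced family $z_1,\dots,z_c$ with $c\le m$ and weight at most $\sum_i\ell(y_i)$. For any reduced generating family, we have
\begin{equation}\label{E:grC}
\dim\gr_jC=\#\{i\mid \ell(z_i)\le j\}\qquad\text{for all } j\ge 0.
\end{equation}
\end{lem}
\begin{proof}
We use induction on $\sum_i(\ell(y_i)+1)$. Suppose the family is not reduced. After renumbering, let $y_1,\dots,y_s$ be a minimal subfamily which is not reduced, with $j=\ell(y_s)$ its largest level. There is a relation
\[
\sum_{i=1}^s\lambda_i\,\sigma(y_i)^{p^{\,j-\ell(y_i)}}=0,
\]
in which every $\lambda_i$ is nonzero by minimality. Hence $y'=\sum_{i=1}^s\lambda_i\,y_i^{p^{\,j-\ell(y_i)}}$ is zero or has level less than $j$. Replace $y_s$ by $y'$, or delete it if $y'=0$. The new family still generates $C$, and induction applies.

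Now let $z_1,\dots,z_c$ be a reduced generating family. Since $C$ is abelian, it is spanned by the elements $z_i^{p^t}$ with $t\ge0$. Those of level $j$ correspond to the indices with $\ell(z_i)\le j$, and their symbols are linearly independent. Therefore the $z_i^{p^t}$ of level at most $j$ form a basis of $C_j$, which gives \eqref{E:grC}.
\end{proof}

Let $L$ be a restricted Lie algebra generated by a set $X$, and let $\g\subseteq L$ be the \emph{ordinary} Lie subalgebra generated by $X$. By Lemma \ref{L:hat} (c), the inclusion of $\g$ extends to a restricted map $\hg\to L$. Its image contains $X$, so we obtain an extension
\begin{equation}\label{E:cover}
0\longrightarrow C\longrightarrow\hg\longrightarrow L\longrightarrow0 .
\end{equation}

\begin{prop}\label{P:cover}
The following hold for the extension \eqref{E:cover}:
\begin{itemize}
\item[(a)] $C$ is central in $U(\g)$, and $u(L)=U(\g)/U(\g)C$.
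\item[(b)] If $L=\langle X\mid r_1,\dots,r_m\rangle$, then $C$ is generated by a reduced family with at most $m$ members and weight at most $b$.
\end{itemize}
\end{prop}
\begin{proof}
(a) The map $\hg\to L$ is injective on $\g$. Hence $[C,\hg]\subseteq C\cap\g=0$ by Lemma \ref{L:hat} (a). The second claim follows from Lemma \ref{L:hat} (b).

(b) The map $F(X)\to L$ factors through a surjection $F(X)\to\hg$. So $C$ is the restricted ideal generated by the images $y_i$ of the $r_i$. These are central by (a), and therefore generate $C$ as a restricted subalgebra. Each $y_i$ is a polynomial of degree at most $\deg r_i$ in elements of $\g$. Thus either $y_i=0$ or $p^{\ell(y_i)}\le\deg r_i$. Discard the $y_i$ which are zero and apply Lemma \ref{L:reduce}.
\end{proof}

\section{Proof of Theorem \ref{thmA}}\label{S:A}
In this section, $\g$ is any Lie algebra and $C$ is a central restricted subalgebra of $\hg$ generated by a reduced family $z_1,\dots,z_c$ of weight $w$. We put $L=\hg/C$ and $\ell_i=\ell(z_i)$. We will prove the three statements of Theorem \ref{thmA} for this $L$, with $w$ in place of $b$. By Proposition \ref{P:cover}, this implies the theorem.
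\medskip

\noindent
\textbf{Proof of Theorem \ref{thmA} (a).} Let $A\subseteq L$ be a subspace of algebraic elements, and let $E\subseteq\hg$ be its preimage. We claim that
\begin{equation}\label{E:grE}
\dim\gr_jE\le c\qquad\text{for all } j\ge0 .
\end{equation}
Take $a_1,\dots,a_s\in E$ of level $j$ with linearly independent symbols. The image of each $a_i$ in $L$ is algebraic. So for all large $t$, there are scalars $\lambda_{i,n}$ such that
\[
a_i^{p^t}-\sum_{n<t}\lambda_{i,n}\,a_i^{p^n}\in C,\qquad 1\le i\le s .
\]
These elements have level $j+t$ and symbols $\sigma(a_i)^{p^t}$, which are linearly independent by Lemma \ref{L:Frob}. Hence $s\le\dim\gr_{j+t}C\le c$, and the claim follows. Combining \eqref{E:grC} with \eqref{E:grE}, we get
\[
\dim A=\sum_{j\ge0}\big(\dim\gr_jE-\dim\gr_jC\big)\le\sum_{j\ge0}\#\{i\mid\ell_i>j\}=w. \qquad\square
\]

\begin{remark}
Suppose $L=\langle X\mid r_1,\dots,r_m\rangle$ is algebraic, and apply \eqref{E:grE} to the cover \eqref{E:cover} with $A=L$ and $j=0$. We obtain $\dim\g\le m$. Since $[L,L]\subseteq\g$, every presentation of $L$ has at least $\dim[L,L]$ relations.
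\end{remark}

For the other two parts, give $u(L)=U(\g)/\sum_iU(\g)z_i$ the image of the PBW filtration.

\begin{lem}\label{L:gr}
If $k$ is algebraically closed, then $\gr u(L)$ is commutative, and is a free module of rank $p^w$ over a graded polynomial subalgebra.
\end{lem}
\begin{proof}
We may write $\sigma(z_i)=x_i^{p^{\ell_i}}$ with $x_i\in\g$. The $x_i$ are linearly independent, because the family is reduced. Extend them to a basis of $\g$ by an ordered set $\{y_\lambda\}$. Consider the ordered monomials
\[
y^\beta x^\alpha z^\gamma\in U(\g),\qquad 0\le\alpha_i<p^{\ell_i},
\]
with $\beta$ and $\gamma$ unrestricted. Their symbols run exactly once through the monomial basis of $S(\g)$. So they form a basis of $U(\g)$ compatible with the filtration. Since the $z_i$ are central, the ideal $\sum_iU(\g)z_i$ is spanned by the monomials with $\gamma\neq0$. Therefore
\[
\gr u(L)=k[y_\lambda]\otimes k[x_1,\dots,x_c]\big/\big(x_1^{p^{\ell_1}},\dots,x_c^{p^{\ell_c}}\big).\qedhere
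\]
\end{proof}

By a \emph{right annihilator} in a ring $R$ we mean a right ideal $\{v\in R\mid Sv=0\}$, where $S\subseteq R$. The \emph{length} of a chain is its number of strict inclusions. A chain of right annihilators in a subring of $R$ gives one of the same length in $R$. Indeed, we can choose the defining sets $S$ to be nested, and then take their right annihilators in $R$.

\begin{lem}\label{L:ann}
Let $R$ be an algebra with an exhaustive $\mathbb N$-filtration. Suppose $\gr R$ is commutative and free of finite rank $n$ over a graded subdomain $P$. Then every chain of right annihilators in $R$ has length at most $n$.
\end{lem}
\begin{proof}
For a right ideal $I$, let $\rk I$ be the rank of the $P$-module $\gr I$, so that $0\le\rk I\le n$. It suffices to prove that $\rk I<\rk I'$ whenever $I$ is a right annihilator properly contained in a right ideal $I'$.

Suppose the ranks are equal. There is $a\in R$ with $aI=0$ and $aI'\ne0$. For $v\in I'$ with $av\neq0$, the integer $\deg(av)-\deg v$ is at most $\deg a$. Choose $v$ for which it is maximal.

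The graded $P$-module $\gr I'/\gr I$ is torsion. So there is $q\in R$, whose symbol $\sigma(q)$ is a nonzero element of $P$, such that $\sigma(v)\sigma(q)\in\gr I$. Note that $\sigma(q)$ is not a zero divisor in $\gr R$. Hence $vq$ has the same symbol as some element of $I$. Subtracting that element from $vq$, we find $v'\in I'$ with
\[
av'=avq,\qquad \deg v'<\deg v+\deg q .
\]
Again because $\sigma(q)$ is not a zero divisor, $av'\ne0$ and $\deg(av')=\deg(av)+\deg q$. Thus $\deg(av')-\deg v'>\deg(av)-\deg v$, contrary to the choice of $v$.
\end{proof}

Put $R=\overline k\otimes u(L)$. The family $z_1,\dots,z_c$ remains reduced after extending scalars. By the last two lemmas, every chain of right annihilators in $R$, or in a subring of $R$, has length at most $p^w$.
\medskip

\noindent
\textbf{Proof of Theorem \ref{thmA} (b).} Let $a\in u(L)$ have minimal polynomial $f$ of degree $e$. Then $R$ contains $\overline k[a]\cong\overline k[T]/(f)$. This ring has a chain of ideals of length $e$. Each of its ideals is generated by a divisor $g$ of $f$, and is the annihilator of $f/g$. Hence $e\le p^w$. \hfill$\square$
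\medskip

\noindent
\textbf{Proof of Theorem \ref{thmA} (c).} By a theorem of Jacobson, Levitzki and Kaplansky, a finitely generated algebra whose elements are algebraic of bounded degree is finite-dimensional \cite[\S6.4]{He}. Together with (b), this proves the first claim.

Let $N$ be a nil subalgebra of $u(L)$, and $M\ne0$ a finitely generated subalgebra of $N$. Then $M$ is finite-dimensional and nil, hence nilpotent. Let $t$ be least with $M^t=0$, and put $M^0=\{1\}$. The right annihilators of $M^0,M^1,\dots,M^t$ form a chain. It is strictly increasing, since $M^iM^{t-i}=0$ while $M^{i-1}M^{t-i}\neq0$ for $1\le i\le t$. So $t\le p^w$. As $M$ was arbitrary, $N^{p^w}=0$. \hfill$\square$

\section{Cohomology and embeddings}\label{S:B}
We return to the cover \eqref{E:cover}, and show that its kernel is controlled by $\HL^2(L)$. Let $C'$ be the span of $\{z^p\mid z\in C\}$.

\begin{prop}\label{P:H2}
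Suppose $X$ is finite and $\HL^2(L)$ is finite-dimensional. Then:
\begin{itemize}
\item[(a)] $\dim C/C'\le|X|+\dim\HL^2(L)$.
\item[(b)] $C$ is generated by a finite reduced family.
\end{itemize}
\end{prop}
\begin{proof}
(a) Write $U=U(\g)$, $\m=U^+$, $Z=u(C)$ and $I=UZ^+$. Then $u(L)=U/I$, and $\m I=I\m$ because $Z$ is central. By the restricted PBW theorem, $U$ is a free $Z$-module. Hence $I\cong U\otimes_ZZ^+$, and
\[
I/\m I\cong Z^+/(Z^+)^2\cong C/C'.
\]
Next, $\Tor_2^{u(L)}(k,k)$ is the kernel of the multiplication $(\m/I)\otimes_{u(L)}(\m/I)\to\m/I$. This multiplication factors through a surjection onto $\m^2/\m I$. So $\Tor_2^{u(L)}(k,k)$ maps onto $(I\cap\m^2)/\m I$, and we have an exact sequence
\[
\Tor_2^{u(L)}(k,k)\longrightarrow I/\m I\longrightarrow\m/\m^2 .
\]
The first term has dual space $\HL^2(L)$, and the last is spanned by $X$.

(b) Choose a basis of $C$ in which the members of each level have linearly independent symbols. The $p$-th powers of its members span $C'$, and they have the same property by Lemma \ref{L:Frob}. Therefore $C_j\cap C'$ is spanned by the $p$-th powers of a basis of $C_{j-1}$. This gives
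\[
\dim C_j\le\dim C_{j-1}+\dim C/C',
\]
so every $C_j$ is finite-dimensional by (a). Choose $n$ with $C=C_n+C'$. For $j>n$ we have $C_j=C_n+(C_j\cap C')$. By induction on $j$, the space $C_n$ generates $C$. Now apply Lemma \ref{L:reduce}.
\end{proof}

\noindent
\textbf{Proof of Theorem \ref{thmB}.} By Proposition \ref{P:cover} (b) or Proposition \ref{P:H2} (b), the algebra $L$ is of the kind treated in Section \ref{S:A}. Hence every nil subalgebra of $u(L)$ is nilpotent.

On the other hand, $W$ contains the linearly independent elements
\[
y_i=(\ad x)^i(y)=\begin{pmatrix}0&t^i\\0&0\end{pmatrix},\qquad i\ge0,
\]
which satisfy $[y_i,y_j]=0$ and $y_i^p=0$. The nonunital subalgebra of $u(W)$ that they generate is commutative and generated by nilpotent elements, so it is nil. It is not nilpotent, since $y_0y_1\cdots y_n\ne0$ in $u(W)$ for all $n$ by the PBW theorem. Thus $u(W)$ does not embed in $u(L)$. An embedding of $W$ in $L$ would induce such an embedding, so none exists. \hfill$\square$

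\section{Connected Hopf algebras}\label{S:C}
We prove Theorem \ref{thmC} by induction on the height. The main difficulty is that the quotients which occur need not be finitely presented. We overcome it with a standard approximation argument.

\begin{lem}\label{L:factor}
Let $X$ be finite, and let $I$ be an ideal of $k\langle X\rangle$. Suppose a finitely presented algebra $A$ maps onto $k\langle X\rangle/I$. Then there is a finite set $S\subseteq I$ such that $A$ maps onto $k\langle X\rangle/I'$ for every ideal $I'$ containing $S$.
\end{lem}
\begin{proof}
Write $A=k\langle Y\rangle/(s_1,\dots,s_t)$ with $Y$ finite. Lift the given surjection to an algebra map $\phi\colon k\langle Y\rangle\to k\langle X\rangle$. For each $x\in X$, choose $g_x$ with $\phi(g_x)-x\in I$. Let $S$ consist of the $\phi(s_i)$ and the $\phi(g_x)-x$.
\end{proof}

\begin{prop}\label{P:quot}
If a finitely presented algebraic algebra $A$ maps onto $u(L)$, then $L$ is finite-dimensional.
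\end{prop}
\begin{proof}
A finite generating set of $u(L)$ lies in $u(L_0)$ for some finitely generated restricted subalgebra $L_0$. By the PBW theorem, $L=L_0$. So $L=F(X)/J$ with $X$ finite, and $u(L)=k\langle X\rangle/(J)$. The set $S$ of Lemma \ref{L:factor} lies in the ideal generated by finitely many nonzero elements $r_1,\dots,r_m\in J$. Hence $A$ maps onto $u(L_1)$, where $L_1=\langle X\mid r_1,\dots,r_m\rangle$. Then $L_1$ is algebraic, so it is finite-dimensional by Corollary \ref{corA}. Finally, $L$ is a quotient of $L_1$.
\end{proof}

Next we show that finite presentation passes to Hopf kernels of finite index. The last step of the proof is Bergman's matrix reduction \cite{Ber}.

\begin{lem}\label{L:index}
Let $H$ be a pointed cocommutative Hopf algebra which is finitely presented as an algebra. Let $\pi\colon H\to B$ be a surjection onto a finite-dimensional Hopf algebra, and put
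\[
K=\{h\in H\mid (1\otimes\pi)\Delta(h)=h\otimes1\}.
\]
Then $K$ is a finitely presented Hopf subalgebra, and $H$ is a free right $K$-module of finite rank.
\end{lem}
\begin{proof}
Cocommutativity makes $K$ a Hopf subalgebra. The Galois map $H\otimes_KH\to H\otimes B$ is surjective, because $\pi$ is surjective and $h\otimes h'\mapsto(h\otimes1)\Delta(h')$ is a bijection of $H\otimes H$. By the theorem of Kreimer and Takeuchi, $H$ is then a finitely generated projective right $K$-module, and $H\#B^*\cong\End(H_K)$; see \cite[Theorems 8.3.1 and 8.3.3]{Mo}. A pointed Hopf algebra is free over every Hopf subalgebra \cite{Ra}. Hence $H_K\cong K^n$ for some finite $n\ge1$, and
\[
H\#B^*\cong M_n(K).
\]

We claim that $H\#B^*$ is finitely presented. Take a finite presentation of $H$ with generating set $X$. Adjoin a basis of $B^*$, its multiplication table including the unit, and the relations
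\[
fx=\sum(f_1\cdot x)f_2
\]
for $x\in X$ and $f$ in the basis. Call the resulting algebra $E$. Induction on the length of words in $X$ shows that multiplication $H\otimes B^*\to E$ is surjective. Its composite with the natural map $E\to H\#B^*$ is the identity. So $E\cong H\#B^*$.

Thus $M_n(K)=k\langle Y\rangle/(s_1,\dots,s_t)$ with $Y$ finite. Choose polynomials $w_{ij}\in k\langle Y\rangle$ representing the matrix units $e_{ij}$. For each $y\in Y$, form a matrix $(y_{ij})$ of new variables, and substitute it for $y$. Let $K'$ be generated by these variables, subject to the entries of the matrix equations $s_l=0$ and $w_{ij}=e_{ij}$. Then $y\mapsto(y_{ij})$ defines a map $M_n(K)\to M_n(K')$. It fixes the matrix units, so it is induced by a map $K\to K'$. An inverse is given by sending $y_{ij}$ to the $(i,j)$ entry of $y\in M_n(K)$. Hence $K\cong K'$ is finitely presented.
\end{proof}

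We now recall the Verschiebung. For a vector space $E$, let $E^{(r)}$ be its extension of scalars along $k\to k$, $\lambda\mapsto\lambda^{p^r}$. If $D$ is a finite-dimensional cocommutative coalgebra, then $\lambda\otimes f\mapsto\lambda f^p$ is an algebra map $(D^*)^{(1)}\to D^*$. Its dual is a coalgebra map $V\colon D\to D^{(1)}$. This map is natural and compatible with tensor products. So it extends to all cocommutative coalgebras, and for a cocommutative Hopf algebra $H$ it is a Hopf algebra map. Its iterates $V^r\colon H\to H^{(r)}$ satisfy
\begin{equation}\label{E:V}
\langle1\otimes f,V^r(h)\rangle=f^{p^r}(h),\qquad f\in H^*,\ h\in H .
\end{equation}
A connected cocommutative Hopf algebra $H$ has \emph{height at most $r$} if $V^r(H^+)=0$. By \eqref{E:V}, this means that $f^{p^r}=0$ for all $f\in H^*$ with $f(1)=0$. Height at most $0$ means $H=k$. Part (b) of the next lemma is classical \cite[\S13.2]{Sw}, and we include its short proof.

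\begin{lem}\label{L:height}
Let $H$ be a connected cocommutative Hopf algebra.
\begin{itemize}
\item[(a)] If $H$ is finitely generated, then it has finite height.
\item[(b)] If $H$ has height at most one, then $H\cong u(\Prim(H))$.
\end{itemize}
\end{lem}
\begin{proof}
(a) The algebra $H$ is generated by a finite-dimensional subcoalgebra $D$ containing $1$. The functionals on $D$ vanishing at $1$ form a nilpotent ideal of $D^*$. Hence $V^r(D\cap H^+)=0$ for large $r$. Since $V^r$ is an algebra map, $V^r(H^+)=0$.

(b) The natural map $u(\Prim(H))\to H$ is injective on primitive elements, hence injective \cite[Lemma 5.3.3]{Mo}. We show by induction on $n$ that its image contains the term $H_n$ of the coradical filtration. Choose an ordered basis $\{e_i\}$ of $\Prim(H)$, and $f_i\in H^*$ with $f_i(1)=0$ and $f_i(e_j)=\delta_{ij}$.

For $n\ge1$, the reduced iterated coproduct $\delta_n\colon H^+\to(H^+)^{\otimes n}$ sends $H_n\cap H^+$ into the symmetric tensors of $\Prim(H)^{\otimes n}$, with kernel $H_{n-1}\cap H^+$. Let $h\in H_n\cap H^+$, and consider the words of length $n$ in which each $e_i$ occurs $\alpha_i$ times. Each has coefficient $(\prod_if_i^{\alpha_i})(h)$ in $\delta_n(h)$. This is zero if some $\alpha_i\ge p$. If all $\alpha_i<p$, then $\delta_n(\prod_ie_i^{\alpha_i})$ is the sum of these words times the nonzero scalar $\prod_i\alpha_i!$. So $h$ is a linear combination of monomials in the $e_i$ modulo $H_{n-1}$.
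\end{proof}

\noindent
\textbf{Proof of Theorem \ref{thmC} (a).} By Lemma \ref{L:height} (a), $H$ has height at most $r$ for some $r$. We use induction on $r$, the case $r=0$ being trivial. For $r\ge1$, consider the Hopf algebra surjection
\[
\pi=V^{r-1}\colon H\longrightarrow B=V^{r-1}(H)\subseteq H^{(r-1)} .
\]
The Hopf algebra $B$ is connected and cocommutative. It has height at most one, since $V(B^+)=V^r(H^+)=0$. So $B\cong u(\Prim(B))$ by Lemma \ref{L:height} (b), and $B$ is finite-dimensional by Proposition \ref{P:quot}.

Let $K$ be as in Lemma \ref{L:index}. It is a finitely presented connected cocommutative Hopf algebra, and it is algebraic because it lies in $H$. Moreover $\pi(K^+)=0$, so $K$ has height at most $r-1$. By induction, $K$ is finite-dimensional. Since $H$ has finite rank over $K$, so is $H$. \hfill$\square$
\medskip

\noindent
\textbf{Proof of Theorem \ref{thmC} (b).} Let $A$ be a finitely presented algebraic algebra mapping onto $H$. Then $H$ is generated by a finite-dimensional subcoalgebra $D$ containing $1$. Let $T$ be the free algebra on $D\cap H^+$, with the bialgebra structure extending the coproduct of $D$. It is cocommutative, and it is connected because it is generated by a connected subcoalgebra. The kernel $I$ of $T\to H$ is a bi-ideal.

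Take $S\subseteq I$ as in Lemma \ref{L:factor}, and a finite-dimensional subcoalgebra $D'\subseteq T$ containing $S$. Then $I\cap D'$ is the kernel of the coalgebra map $D'\to H$, so it is a coideal. The ideal $I'$ that it generates is a finitely generated bi-ideal. Thus $T/I'$ is a finitely presented connected cocommutative bialgebra, and hence a Hopf algebra \cite[\S5.2]{Mo}. It is a quotient of $A$, so it is algebraic. By (a), it is finite-dimensional, and so is its quotient $H$. \hfill$\square$
\medskip

\noindent
\textbf{Proof of Theorem \ref{thmC} (c).} Let $G$ be the group of group-like elements. They are linearly independent, so $G$ is finite if $H$ is finite-dimensional. Conversely, suppose $G$ is finite. By the Cartier--Gabriel--Kostant theorem \cite[\S5.6]{Mo}, we have $H\cong K\#kG$, where $K$ is the connected component of $1$. This $K$ is the Hopf subalgebra attached by Lemma \ref{L:index} to the projection $H\to kG$, so it is finitely presented. It is finite-dimensional by (a), and therefore so is $H$. \hfill$\square$
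\medskip

The remaining pointed cocommutative case is a problem about groups, which our method does not reach.

\begin{ques}
Is there an infinite finitely presented group whose group algebra over $k$ is algebraic?
\end{ques}

\end{document}
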